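\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\GL}{\mathrm{GL}^+(2)}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
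\DeclareMathOperator{\im}{Im}

\title[Singular minimizers in planar elasticity]{Energy minimizers with unbounded strain in planar isotropic polyconvex elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that energy minimizers in two-dimensional nonlinear elasticity can be singular at an interior point. The stored energy is smooth, homogeneous, frame-indifferent, isotropic and strictly polyconvex. It has neo-Hookean growth and blows up at any prescribed rate under total compression. For smooth injective displacement data on a disc, its unique minimizer is a quasiconformal homeomorphism whose gradient is unbounded at the centre. The main work is the construction of the inverse deformation. This is a homeomorphism that minimizes a convex isotropic functional although its gradient vanishes at a point.
\end{abstract}

\maketitle

\section{Introduction}

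The stable equilibria of a homogeneous hyperelastic body $\Omega\subset\R^n$ are modelled as minimizers of
\begin{equation}\label{energy}
 \Ical(v)=\int_\Omega W(\nabla v)\dd x
\end{equation}
among orientation-preserving deformations $v:\Omega\to\R^n$ with given boundary values. The stored energy $W$ has to be frame-indifferent and to satisfy $W(F)\to\infty$ as $\det F\to0$. Polyconvexity is compatible with both requirements and, together with coercivity, yields minimizers \cite{Bal77}. Whether these are smooth is a basic open question of the theory, see \cite[Problem~3]{Bal02}. For weak growth, minimizers may open cavities \cite{Bal82}. In the plane, however, quadratic growth already makes every deformation of finite energy continuous \cite{VoG76}.

More is known if the physical requirements are dropped. Minimizers of uniformly quasiconvex integrals with controlled growth are smooth off a closed null set \cite{Eva86}. For $n\geq3$, singularities occur even for uniformly convex integrands \cite{Nec77,SvY02,MoS16}. For $n=2$, minimizers of smooth uniformly convex integrals with bounded Hessian are smooth, whereas polyconvex integrals can have nowhere $C^1$ critical points \cite{MuS03,Sze04}. Bevan \cite{Bev05} found non-$C^1$ minimizers of strictly polyconvex functionals on $\R^{2\times2}$. The first singular planar minimizer of a smooth, strongly polyconvex integrand is due to Guerra and Tione \cite{GuT26b}. It is a Lipschitz map with values in $\R^6$. To our knowledge, none of these planar examples has a smooth integrand that is admissible in elasticity.

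Within planar elasticity, the available results point rather towards interior regularity. For energies of neo-Hookean type, $C^{1,\beta}$ equilibria are smooth \cite{BOP91}. For conformally invariant, frame-indifferent, strongly polyconvex energies, orientation-preserving stationary points are $C^1$ \cite{GuT26a}. The singular configurations that we know of come from a double covering \cite{BOP91,BeY08}, from a boundary point at which the boundary conditions force a change of angle \cite{FHM03}, or from self-contact \cite{AKM24}. A different, three-dimensional mechanism is studied in \cite{BHMR26}.

In this article, we give a negative answer to the regularity question for planar isotropic polyconvex materials with neo-Hookean growth, see Theorem~\ref{thm:main}. The body is a disc, the boundary datum is a smooth embedding, and the minimizer is unique and injective. Nevertheless, its gradient blows up at the centre. We are not aware of an earlier interior singularity of this kind, even for an anisotropic material.

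We use two classical ideas. The first is to build the integrand around the intended minimizer, as in \cite{Nec77,SvY02}. The second is to exchange the reference and the deformed configuration \cite{Shi67,Bal77b}, which turns certain polyconvex problems into convex ones, as in \cite{AIMO05}. We are thus led to look for a homeomorphism of bounded distortion that minimizes a convex isotropic functional and whose gradient vanishes at a point. For the Dirichlet integral, Lewy's theorem \cite{Lew36} excludes this, and the Jacobian is also positive for $p$-harmonic maps with smooth convex boundary data \cite{IKO16}. Lewy's theorem is known to fail for other linear elliptic systems \cite{AlN09}, but these lack the rotational invariance that we need. The decisive step is Lemma~\ref{lem:matching}. There we prescribe a stress field with threefold symmetry and compute the matching strain. A second harmonic in the pressure makes the degree of homogeneity of the resulting map larger than one.

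\subsection{Setup of the problem and main results}

Let $\Omega\subset\R^2$ be the open unit disc and $\GL=\{F\in\R^{2\times2}:\det F>0\}$. We fix a volumetric penalty $h\in C^\infty((0,\infty);[0,\infty))$ with
\begin{equation}\label{h}
 h''>0,\qquad \lim_{\delta\to0}h(\delta)=\infty,\qquad \limsup_{\delta\to\infty}\frac{h(\delta)}{\delta}<\infty .
\end{equation}
Examples are $\delta-\log\delta$, $\delta^{-s}$ with $s>0$, and $e^{1/\delta}$. We consider stored energies $W\in C^\infty(\GL)$ with the following properties.
\begin{itemize}
\item[(W1)] \emph{Frame-indifference and isotropy.} $W(RF)=W(QFQ^T)=W(F)$ for all $R\in\SO(2)$ and $Q\in\mathrm O(2)$.
\item[(W2)] \emph{Strict polyconvexity.} $W(F)=g(F,\det F)$ with a strictly convex $g:\R^{2\times2}\times(0,\infty)\to\R$, which is smooth and has a positive definite Hessian at every $(F,\delta)$ with $F\neq0$.
\item[(W3)] \emph{Natural state.} $W\geq0$, and $W(F)=0$ exactly for $F\in\SO(2)$.
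\item[(W4)] \emph{Neo-Hookean growth.} There are $c,C>0$ with
\[
 c\big(|F|^2+h(\det F)\big)-C\leq W(F)\leq C\big(|F|^2+h(\det F)+1\big).
\]
\end{itemize}
In particular, (W2) makes $W$ strongly elliptic at every $F\in\GL$. For $u\in W^{1,2}(\Omega;\R^2)$, the admissible deformations with the boundary values of $u$ are
\[
 \Acal(u)=\{v\in u+W^{1,2}_0(\Omega;\R^2):\det\nabla v>0\text{ a.e.}\}.
\]
Competitors are not required to be injective.

\begin{theorem}\label{thm:main}
There is $\alpha_0\in(\frac12,1)$ such that for every $\alpha\in(\alpha_0,1)$ and every $h$ as in \eqref{h}, there exist $W\in C^\infty(\GL)$ satisfying {\rm(W1)--(W4)} and a homeomorphism $u:\R^2\to\R^2$ with the following properties.

a) The map $u$ is positively homogeneous of degree $\alpha$, and it is a smooth orientation-preserving diffeomorphism of $\R^2\setminus\{0\}$.

b) The map $u$ has finite energy and is the unique minimizer of $\Ical$ in $\Acal(u)$.

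In particular, both principal stretches of the minimizer are comparable to $|x|^{\alpha-1}$, and $u$ is not Lipschitz continuous near the origin.
\end{theorem}

The singularity is not caused by a concentrated force, and the stress stays bounded.

\begin{corollary}\label{cor:equilibrium}
The minimizer constructed in Theorem~\ref{thm:main} solves
\begin{equation}\label{EL}
 \Div DW(\nabla u)=0\qquad\text{and}\qquad \Div\big(W(\nabla u)\Id-\nabla u^TDW(\nabla u)\big)=0
\end{equation}
in the sense of distributions on $\Omega$. Its Cauchy stress is of class $C^1$ on $u(\Omega)$. Moreover, given $p<\infty$ and $s\in[1,2)$, one can choose $\alpha$ such that $u\in W^{1,p}(\Omega;\R^2)\cap W^{2,s}(\Omega;\R^2)$.
\end{corollary}

Both statements rest on a result about convex functionals. We call a norm $N$ on $\R^{2\times2}$ \emph{admissible} if it is smooth away from $0$, satisfies $N(QAR)=N(A)$ for $Q,R\in\SO(2)$, and has $\ker D^2N(A)=\R A$ for every $A\neq0$.

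\begin{theorem}\label{thm:convex}
There is $\beta_0\in(1,2)$ such that for every $\beta\in(1,\beta_0)$, there exist an exponent $q>2$ with $q(\beta-1)>1$, an admissible norm $N$, and a homeomorphism $w\in C^1(\R^2;\R^2)$ with the following properties.

a) The map $w$ is positively homogeneous of degree $\beta$, so that $\nabla w(0)=0$. It is a smooth orientation-preserving diffeomorphism of $\R^2\setminus\{0\}$ and satisfies $|\nabla w|^2\leq4\det\nabla w$.

b) For $G=N^q$, there is $V\in C^1(\R^2;\R^2)$ with $DG(\nabla w)=\cof\nabla V$. Consequently, on every bounded open set $U$, the map $w$ is the unique minimizer of $\int_UG(\nabla v)\dd y$ among $v\in w+W^{1,q}_0(U;\R^2)$.
\end{theorem}

\begin{remark}
a) The minimizer in Theorem~\ref{thm:main} is $u=w^{-1}$. The construction shows that its boundary values tend to the identity in $C^\infty(\partial\Omega)$ as $\alpha\to1$. The energy $W$ depends on $\alpha$.

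b) Near large dilations, our $W$ is a null Lagrangian plus a function that is homogeneous of degree $2-q<0$. Its ellipticity constant is therefore positive on compact subsets of $\GL$, but tends to zero along $\lambda\Id$ as $\lambda\to\infty$. In particular, $W$ is not strongly polyconvex in the uniform sense of \cite{GuT26a,GuT26b}.

c) Our argument does not cover coercivity of order $|F|^p$ with $p>2$, or penalties $h$ that are superlinear at infinity. The Jacobian of $u$ is bounded away from zero on $\Omega$, so the example does not address \cite[Problem~6]{Bal02}.
\end{remark}

Section~\ref{sec:prelim} fixes the notation, recalls two standard identities, and provides the building blocks for $w$ and $N$. We assemble them in Section~\ref{sec:convex} to prove Theorem~\ref{thm:convex}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:elastic} and Corollary~\ref{cor:equilibrium} in Section~\ref{sec:equilibrium}.

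\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

For $A,B\in\R^{2\times2}$, we write $A:B=\tr(AB^T)$ and $|A|^2=A:A$. The cofactor matrix is $\cof A$, and $\adj A=(\cof A)^T$, so that $A\adj A=(\det A)\Id$. The divergence of a matrix field is taken row by row.

Identifying $\R^2$ with $\C$, we define $A^\pm\in\C$ by $Az=A^+z+A^-\bar z$. Then
\[
 \det A=|A^+|^2-|A^-|^2\qquad\text{and}\qquad|A|^2=2|A^+|^2+2|A^-|^2 .
\]
A matrix $A\in\GL$ has the singular values $\lambda_{1,2}=|A^+|\pm|A^-|$. Its \emph{logarithmic distortion} $\ell(A)=\log(\lambda_1/\lambda_2)$ satisfies $\tanh(\ell(A)/2)=|A^-|/|A^+|$.

Points of the deformed configuration are written as $y=re^{i\theta}$, with polar frame $e_r,e_\theta$. For $\psi\in\R$, we set
\[
 Z(\psi)=\cos\psi\,(e_r\otimes e_r-e_\theta\otimes e_\theta)+\sin\psi\,(e_r\otimes e_\theta+e_\theta\otimes e_r).
\]
This is a symmetric matrix with eigenvalues $\pm1$. The mean value of a periodic function of $\theta$ is denoted by $\mean{\cdot}$. All expansions in a small parameter $\eps$ hold uniformly in $\theta$, together with any fixed number of $\theta$-derivatives.

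\subsection{Some basic observations}

An admissible norm $N$ depends only on $(|A^+|,|A^-|)$. Hence $N(\adj A)=N(QAQ^T)=N(A)$ for all $Q\in\mathrm O(2)$, and there is a function $\Phi_N$, smooth on $(0,\infty)$, with
\begin{equation}\label{Phi}
 N(A)^2=(\det A)\,e^{\Phi_N(\ell(A))},\qquad A\in\GL.
\end{equation}
Suppose that a norm $N$ is smooth away from $0$ and that $\Theta',\Theta''>0$ on $(0,\infty)$. Then
\begin{equation}\label{composition}
 D^2(\Theta\circ N)=\Theta''(N)\,DN\otimes DN+\Theta'(N)\,D^2N
\end{equation}
is positive definite at $A\neq0$ if and only if $\ker D^2N(A)=\R A$. Indeed, both terms are positive semidefinite, $A\in\ker D^2N(A)$, and $DN(A):A\neq0$.

\begin{lemma}[Energy-momentum tensor]\label{lem:EM}
For a function $G$ of class $C^2$ on an open set of matrices, let $T(A)=G(A)\Id-A^TDG(A)$.

a) If $w$ is of class $C^2$ with gradient in that set, then $\Div T(\nabla w)=-\nabla w^T\Div DG(\nabla w)$.

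b) Let $G=N^q$ with $N$ admissible. If $A\in\GL$ and $A^TA=j\,(\cosh\ell\,\Id+\sinh\ell\,Z(\psi))$ with $j,\ell>0$, then $G(A)=(je^{\Phi_N(\ell)})^{q/2}$ and
\[
 T(A)=-G(A)\Big(\big(\tfrac q2-1\big)\Id+\tfrac q2\,\Phi_N'(\ell)\,Z(\psi)\Big).
\]
\end{lemma}

\begin{proof}
Part a) is the chain rule. In b), the singular values are $\lambda_{1,2}=\sqrt j\,e^{\pm\ell/2}$, so $\det A=j$ and $\ell(A)=\ell$. By isotropy, $A^TDG(A)$ has the same eigenvectors as $A^TA$, with eigenvalues $\lambda_i\,\partial G/\partial\lambda_i$. According to \eqref{Phi}, these equal $\frac q2G(A)(1\pm\Phi_N'(\ell))$.
\end{proof}

\begin{lemma}[Null Lagrangians]\label{lem:null}
Let $u,v\in W^{1,2}(\Omega;\R^2)$ with $v-u\in W_0^{1,2}(\Omega;\R^2)$. If $f\in C(\R^2)$ is bounded and $V\in C^1_c(\R^2;\R^2)$, then
\begin{align*}
 \int_\Omega f(v)\det\nabla v\dd x&=\int_\Omega f(u)\det\nabla u\dd x,\\
 \int_\Omega\tr\big(\nabla V(v)\nabla v\big)\dd x&=\int_\Omega\tr\big(\nabla V(u)\nabla u\big)\dd x .
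\end{align*}
\end{lemma}

\begin{proof}
First let $u,v$ be smooth on $\overline\Omega$ and equal near $\partial\Omega$. For smooth $f$, the form $f\dd y_1\wedge\mathrm dy_2$ is exact, so the first identity is Stokes' theorem. It extends to continuous $f$ by locally uniform approximation. The second identity holds because the integrands are $\Div(V\circ v)$ and $\Div(V\circ u)$. The general case follows by density, since all the integrals are continuous under strong convergence in $W^{1,2}$.
\end{proof}

\subsection{Building blocks for the inverse deformation}

We will prescribe the tensor $T(\nabla w)$ first and recover $w$ and $N$ from it afterwards. By Lemma~\ref{lem:EM}~b), this tensor determines the principal directions of $\nabla w$ and the values of $\Phi_N'$ along $w$. The first lemma gives a condition under which such values come from an admissible norm.

\begin{lemma}[Prescribing the response]\label{lem:norm}
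Let $I\subset(0,\infty)$ be a nondegenerate compact interval. Suppose that $E\in C^\infty(I)$ satisfies
\[
 E'\geq0\qquad\text{and}\qquad1<E(\ell)<\coth(\ell/2)\quad\text{for }\ell\in I .
\]
Then there is an admissible norm $N$ with $\Phi_N'=E$ on $I$.
\end{lemma}

\begin{proof}
We regard $E$ as a function of $k=\tanh(\ell/2)$ on a compact subinterval of $(0,1)$. There we define
\[
 \sigma(k)=\frac{E-k}{1-kE}>0,\qquad\text{so that}\qquad\sigma'(k)=\frac{(1-k^2)\frac{\mathrm dE}{\mathrm dk}+E^2-1}{(1-kE)^2}>0 .
\]
Extend $\sigma$ to a smooth function on $[0,\infty)$ with $\sigma'>0$ and with $\sigma(k)=k$ for all sufficiently small and all sufficiently large $k$. Set
\[
 n(k)=\exp\int_0^k\frac{\sigma(t)}{1+t\sigma(t)}\dd t .
\]
Then $n-kn'=n/(1+k\sigma)>0$ and $n'/(n-kn')=\sigma$. Differentiating the last identity gives $nn''=\sigma'\,(n-kn')^2>0$.

For $a=|A^+|>0$ and $b=|A^-|$, we define $N(A)=a\,n(b/a)$. For small and for large $k$, the function $n$ is a constant multiple of $\sqrt{1+k^2}$. Hence $N$ extends to all matrices. It is a multiple of the Frobenius norm near every $A\neq0$ with $ab=0$, and it is smooth away from $0$.

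Now let $a,b>0$ and $k=b/a$. Write $B^\pm=(x_\pm+iy_\pm)A^\pm/|A^\pm|$ with real $x_\pm,y_\pm$. Then
\[
 D^2N(A)[B,B]=\frac{n''}{a}(kx_+-x_-)^2+\frac{n-kn'}{a}\,y_+^2+\frac{n'}{b}\,y_-^2 .
\]
This is nonnegative and vanishes only for $B\in\R A$. Since $N$ is also even, one-homogeneous and positive away from $0$, it is an admissible norm.

Finally, $e^{\Phi_N(\ell)}=n(k)^2/(1-k^2)$ and $\mathrm dk/\mathrm d\ell=(1-k^2)/2$. Therefore, on $I$,
\[
 \Phi_N'(\ell)=(1-k^2)\frac{\sigma}{1+k\sigma}+k=\frac{\sigma+k}{1+k\sigma}=E.\qedhere
\]
\end{proof}

Next, we choose the stress field. Its pressure has the angular profile
\begin{equation}\label{P}
 P(\theta)=1-\tfrac12\cos3\theta-\tfrac1{12}\cos6\theta ,
\end{equation}
which satisfies
\begin{equation}\label{Pprime}
 P\geq\tfrac5{12}\qquad\text{and}\qquad P'(\theta)=\big(\tfrac32+\cos3\theta\big)\sin3\theta .
\end{equation}
We take the degree of homogeneity slightly above $1$. At degree $1$ there is a trace-free equilibrated field, which corresponds to a simple zero of a holomorphic quadratic differential. Because of this resonance, the deviatoric part of our field is much larger than its pressure.

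\begin{lemma}[An equilibrated stress field]\label{lem:stress}
There are real functions $\rho>0$ and $\psi$, smooth in $(\theta,\eps)$ for $\theta\in\R$ and small $|\eps|$, with the following properties. As functions of $\theta$, both $\rho$ and $\psi+3\theta$ are $\frac{2\pi}3$-periodic, $\rho$ is even and $\psi$ is odd. Moreover,
\begin{equation}\label{psi}
 \rho=1+O(\eps),\qquad\psi=-3\theta-\eps\big(\tfrac{17}{72}\sin3\theta+\tfrac1{12}\sin6\theta+\tfrac5{216}\sin9\theta\big)+O(\eps^2).
\end{equation}
For $\eps>0$, the field
\begin{equation}\label{S}
 S=r^{1+\eps}\Big(P\Id+\frac\rho\eps\,Z(\psi)\Big)
\end{equation}
satisfies $\Div S=0$ in $\R^2\setminus\{0\}$.
\end{lemma}

\begin{proof}
Put $\kappa=1+\eps$ and $\zeta=\eps^{-1}\rho e^{i\psi}$. The polar components of \eqref{S} are
\[
 S_{rr}=r^\kappa(P+\re\zeta),\qquad S_{\theta\theta}=r^\kappa(P-\re\zeta),\qquad S_{r\theta}=r^\kappa\im\zeta .
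\]
Thus, $\Div S=0$ amounts to
\[
 \kappa P+(\kappa+2)\re\zeta+\im\zeta'=0\qquad\text{and}\qquad P'+(\kappa+2)\im\zeta-\re\zeta'=0,
\]
that is, to $(\kappa+2)\zeta-i\zeta'=-\kappa P-iP'$. In terms of Fourier coefficients, this equation is solved by
\[
 \zeta_n=\frac{n-\kappa}{n+\kappa+2}\,P_n .
\]
The nonzero coefficients of $P$ are $P_0=1$, $P_{\pm3}=-\frac14$ and $P_{\pm6}=-\frac1{24}$. We obtain $\zeta_{-3}=\frac1\eps+\frac14$. The other coefficients are smooth at $\eps=0$, where they take the values
\[
 \zeta_0=-\tfrac13,\qquad\zeta_{-6}=-\tfrac7{72},\qquad\zeta_3=-\tfrac1{12},\qquad\zeta_6=-\tfrac5{216}.
\]
Hence $\Sigma:=\eps e^{3i\theta}\zeta$ is smooth up to and across $\eps=0$, and
\[
 \Sigma=1+\eps\big(\tfrac14-\tfrac13e^{3i\theta}-\tfrac7{72}e^{-3i\theta}-\tfrac1{12}e^{6i\theta}-\tfrac5{216}e^{9i\theta}\big)+O(\eps^2).
\]
It is $\frac{2\pi}3$-periodic and satisfies $\Sigma(-\theta)=\overline{\Sigma(\theta)}$. The functions $\rho=|\Sigma|$ and $\psi=-3\theta+\arg\Sigma$, with the principal argument, have all the stated properties.
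\end{proof}

The third lemma recovers a homogeneous map from its distortion and its principal directions. Given functions $\ell$ and $\psi$ of $\theta$, we abbreviate
\begin{equation}\label{M}
 M=\cosh\ell+\sinh\ell\cos\psi>0 .
\end{equation}

\begin{lemma}[Prescribing the distortion]\label{lem:map}
Let $\ell,\psi\in C^\infty(\R)$, where $\ell$ is even, $\psi$ is odd, and $\ell$ and $e^{i\psi}$ are $2\pi$-periodic. Suppose that
\begin{equation}\label{closing}
 \beta\,\mean{1/M}=1 .
\end{equation}
Then there is a positively $\beta$-homogeneous homeomorphism $w$ of $\R^2$ that is a smooth orientation-preserving diffeomorphism of $\R^2\setminus\{0\}$ and satisfies
\begin{equation}\label{metric}
 \nabla w^T\nabla w=r^{2\beta-2}j\,\big(\cosh\ell\,\Id+\sinh\ell\,Z(\psi)\big).
\end{equation}
Here $j=j(\theta)>0$ obeys
\begin{equation}\label{j}
 \frac{j'}j=(2\beta+\psi')\frac{\sinh\ell\sin\psi}M-\ell'\,\frac{\sinh\ell+\cosh\ell\cos\psi}M .
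\end{equation}
\end{lemma}

\begin{proof}
We set $w(re^{i\theta})=r^\beta m(\theta)e^{i\varphi(\theta)}$, where
\[
 m(\theta)=\exp\int_0^\theta\frac{\beta\sinh\ell\sin\psi}M\dd t\qquad\text{and}\qquad\varphi(\theta)=\int_0^\theta\frac\beta M\dd t .
\]
The first integrand is odd and periodic, so $m$ is $2\pi$-periodic. Furthermore, $\varphi'>0$, and \eqref{closing} gives $\varphi(\theta+2\pi)=\varphi(\theta)+2\pi$. This yields the mapping properties of $w$.

The polar derivatives are
\[
 \nabla w\,e_r=\beta r^{\beta-1}me^{i\varphi}\qquad\text{and}\qquad\nabla w\,e_\theta=r^{\beta-1}(m'+im\varphi')e^{i\varphi}.
\]
With $j=\beta^2m^2/M$, we find $\beta^2m^2=jM$, $\beta mm'=j\sinh\ell\sin\psi$ and
\[
 m'^2+m^2\varphi'^2=j\,\frac{1+\sinh^2\ell\,\sin^2\psi}{M}=j\,(\cosh\ell-\sinh\ell\cos\psi).
\]
This proves \eqref{metric}. Equation \eqref{j} is the identity $j'/j=2m'/m-M'/M$ written out.
\end{proof}

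It remains to match the distortion to the stress field. In the next lemma, $\mu$ will play the role of $2/q$, and $d$ that of $\Phi_N'(\ell)$.

\begin{lemma}[Matching distortion and stress]\label{lem:matching}
For every sufficiently small $\eps>0$, there are a number $\beta$, depending continuously on $\eps$, and an even, $\frac{2\pi}3$-periodic function $\ell\in C^\infty(\R)$ with
\begin{equation}\label{beta}
 \beta=1+\frac{\eps^3}{18}+O(\eps^4)\qquad\text{and}\qquad\ell=\eps^2+O(\eps^3),
\end{equation}
such that the following holds. Let $\rho,\psi$ be as in Lemma~\ref{lem:stress}, let $M$ be as in \eqref{M}, and put
\begin{equation}\label{mud}
 \mu=\frac{2(\beta-1)}{1+\eps},\qquad d=(1-\mu)\frac{\rho}{\eps P}.
\end{equation}

a) The condition \eqref{closing} is satisfied, and
\begin{equation}\label{ODE}
 \ell'\Big(d-\frac{\sinh\ell+\cosh\ell\cos\psi}M\Big)=\mu\frac{P'}P-(2\beta+\psi')\frac{\sinh\ell\sin\psi}M .
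\end{equation}

b) We have $d=E\circ\ell$ with a function $E$ that satisfies the assumptions of Lemma~\ref{lem:norm} on $I=\ell(\R)$.
\end{lemma}

\begin{proof}
\textit{Step 1: Periodic solutions of \eqref{ODE}.}
We write $\beta=1+\gamma\eps^3$ with a parameter $\gamma\in[0,1]$, and $\ell=\eps^2s$. After division by $\eps$, equation \eqref{ODE} reads
\[
 s'\Big(\frac{(1-\mu)\rho}P-\eps\,\frac{\sinh\ell+\cosh\ell\cos\psi}M\Big)
 =\eps\Big(\frac{2\gamma\eps}{1+\eps}\frac{P'}P-(2\beta+\psi')\frac{\sinh(\eps^2s)}{\eps^2}\frac{\sin\psi}M\Big).
\]
The bracket on the left equals $1/P$ at $\eps=0$. Hence the equation has the form $s'=\eps\Lambda(\theta,s,\eps,\gamma)$, where $\Lambda$ is smooth for $s\in[0,2]$ and small $|\eps|$. At $\eps=0$ we have $2\beta+\psi'=-1$, $\sin\psi=-\sin3\theta$ and $M=1$, so
\[
 \Lambda(\theta,s,0,\gamma)=-sP(\theta)\sin3\theta .
\]
Moreover, $\Lambda$ is odd and $\frac{2\pi}3$-periodic in $\theta$.

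For small $|\eps|$, the solution with $s(0)=1$ exists on $[-\frac\pi3,\frac\pi3]$ and depends smoothly on $(\eps,\gamma)$. By uniqueness, it is even. In particular, $s(-\frac\pi3)=s(\frac\pi3)$, so it extends to a smooth $\frac{2\pi}3$-periodic solution. Uniformly in $\gamma$,
\begin{equation}\label{s}
 s=1+\eps s_1+O(\eps^2),\qquad\text{where } s_1'=-P\sin3\theta .
\end{equation}

\textit{Step 2: The degree of homogeneity.}
An integration by parts and \eqref{P} give
\[
 \mean{s_1\cos3\theta}=\tfrac13\mean{P\sin^23\theta}=\tfrac13\big(\tfrac12+\tfrac1{48}\big)=\tfrac{25}{144}.
\]
From \eqref{psi}, we obtain
\[
 \cos\psi=\cos3\theta-\eps\sin3\theta\,\big(\tfrac{17}{72}\sin3\theta+\tfrac1{12}\sin6\theta+\tfrac5{216}\sin9\theta\big)+O(\eps^2).
\]
Consequently,
\[
 \mean{s\cos\psi}=\eps\big(\tfrac{25}{144}-\tfrac{17}{144}\big)+O(\eps^2)=\frac\eps{18}+O(\eps^2).
\]
Since $1/M=1-\eps^2s\cos\psi+O(\eps^4)$, it follows that
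\[
 \beta\mean{1/M}-1=\eps^3\,\Xi(\eps,\gamma)
\]
with a smooth function $\Xi$ satisfying $\Xi(0,\gamma)=\gamma-\frac1{18}$. The implicit function theorem provides a smooth function $\gamma(\eps)=\frac1{18}+O(\eps)$ with $\Xi(\eps,\gamma(\eps))=0$. This choice proves \eqref{beta} and a).

\textit{Step 3: Monotonicity of the response.}
By Whitney's theorem \cite{Whi43}, a smooth even function of $t$ is a smooth function of $t^2$. Apply this at $\theta=0$ and at $\theta=\frac\pi3$. It shows that every smooth, even, $\frac{2\pi}3$-periodic function has the form $f(\theta)=\tilde f(\cos3\theta)$ with $\tilde f\in C^\infty([-1,1])$. Here,
\[
 \tilde f'(\cos3\theta)=-\frac{f'(\theta)}{3\sin3\theta}.
\]
Since $f'$ vanishes at the zeros of $\sin3\theta$, we have $\|\tilde f'\|_\infty\leq C\|f''\|_\infty$.

We use this for $s$ and for $\eps d=1/P+O(\eps)$. By \eqref{s} and \eqref{Pprime},
\[
 \tilde s'(\cos3\theta)=\frac\eps3P+O(\eps^2)\qquad\text{and}\qquad\eps\tilde d'(\cos3\theta)=\frac{\frac32+\cos3\theta}{3P^2}+O(\eps).
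\]
For small $\eps>0$, both derivatives are positive on all of $[-1,1]$. Thus $\tilde\ell=\eps^2\tilde s$ is a diffeomorphism of $[-1,1]$ onto $I\subset(0,\infty)$, and $E=\tilde d\circ\tilde\ell^{-1}$ is smooth with $E'>0$. Finally, $E$ is comparable to $\eps^{-1}$, while $\coth(\ell/2)\geq2/\ell\geq\eps^{-2}$. Hence $1<E<\coth(\ell/2)$ for small $\eps$.
\end{proof}

\section{Proof of the main results}

\subsection{The convex functional}\label{sec:convex}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
\textit{Step 1: Choice of $q$, $N$ and $w$.}
By \eqref{beta} and continuity, every $\beta>1$ close enough to $1$ arises in Lemma~\ref{lem:matching} for some small $\eps>0$. Fix this $\eps$ and set
\[
 q=\frac2\mu=\frac{1+\eps}{\beta-1}>2 .
\]
Lemma~\ref{lem:matching}~b) and Lemma~\ref{lem:norm} yield an admissible norm $N$ with $\Phi_N'(\ell(\theta))=d(\theta)$ for all $\theta$. Let $w$ be the map of Lemma~\ref{lem:map}. As $\beta>1$, it is of class $C^1$ on $\R^2$ with $\nabla w(0)=0$. By \eqref{metric},
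\[
 |\nabla w|^2=2\cosh\ell\,\det\nabla w\leq4\det\nabla w .
\]
This proves a).

\textit{Step 2: The Euler--Lagrange equation.}
Let $G=N^q$. Combining \eqref{j} with \eqref{ODE}, we see that
\[
 \big(\log j+\Phi_N(\ell)\big)'=\frac{j'}j+d\,\ell'=\frac2q\,\frac{P'}P .
\]
Since $q(\beta-1)=1+\eps$, Lemma~\ref{lem:EM}~b) shows that $G(\nabla w)=c\,r^{1+\eps}P$ for a constant $c>0$. By \eqref{mud}, we have $\frac q2Pd=(\frac q2-1)\rho/\eps$. The same lemma therefore gives
\begin{equation}\label{T=S}
 T(\nabla w)=-c\,r^{1+\eps}\Big(\big(\tfrac q2-1\big)P\Id+\tfrac q2Pd\,Z(\psi)\Big)=-c\big(\tfrac q2-1\big)S .
\end{equation}
This field is divergence-free in $\R^2\setminus\{0\}$ by Lemma~\ref{lem:stress}. As $\nabla w$ is invertible there, Lemma~\ref{lem:EM}~a) shows that $\tau:=DG(\nabla w)$ is divergence-free in $\R^2\setminus\{0\}$ as well.

\textit{Step 3: Minimality.}
Away from the origin, the rows of $\cof\tau$ are curl-free. They are homogeneous of degree $\nu=(q-1)(\beta-1)>0$. By Euler's identity, the map
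\[
 V(y)=\frac1{1+\nu}\,(\cof\tau(y))\,y
\]
belongs to $C^1(\R^2;\R^2)$ and has gradient $\cof\tau$. Hence $\tau=\cof\nabla V$. In particular, $\Div\tau=0$ in the sense of distributions on $\R^2$. Since $G$ is strictly convex, b) follows.
\end{proof}

\subsection{The elastic energy}\label{sec:elastic}

Inversion transforms $G$ into the polyconvex density $(\det F)\,G(F^{-1})$, which decays under large dilations. Adding a multiple of the null Lagrangian $\det F$ restores quadratic growth on matrices of bounded distortion. The further modifications below produce (W2)--(W4) and leave the density unchanged along $w^{-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha_0=1/\beta_0$. We take $q,N,G,w,V$ from Theorem~\ref{thm:convex} for $\beta=1/\alpha$, and set $u=w^{-1}$. Then a) holds, and $u\in W^{1,2}(\Omega;\R^2)$ by homogeneity. We write $K=u(\overline\Omega)$ and $\tau=DG(\nabla w)$.

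\medskip
\textit{Step 1: Definition of $W$.}
Choose $\xi\in C^\infty(\R)$ with $0\leq\xi(t)\leq\max\{t,0\}^{q/2}$ and $\xi(t)=t^{q/2}$ for $t\geq\frac14$. Let
\[
 G_1(A)=G(A)-\eta\,|A|^q\,\xi\Big(\frac{\det A}{|A|^2}\Big),\qquad G_1(0)=0 .
\]
By \eqref{composition} and homogeneity, we can fix $\eta>0$ so small that $G_1$ is positive and has a positive definite Hessian away from $0$. Then $N_1=G_1^{1/q}$ is the gauge of the symmetric convex body $\{G_1\leq1\}$. By \eqref{composition} again, it is an admissible norm. For $A\in\GL$,
\begin{equation}\label{split}
 G(A)\leq G_1(A)+\eta(\det A)^{q/2},\qquad\text{with equality if }|A|^2\leq4\det A .
\end{equation}

Since $K$ is compact, there is $t_1>0$ such that
\begin{equation}\label{t1}
 N_1(\nabla w(y))\leq t_1\qquad\text{and}\qquad\tau(y):A<t_1^{q-1}N_1(A)\qquad\text{for all }y\in K,\ A\neq0 .
\end{equation}
Fix $\delta_0\in(0,1)$ such that $N_1(A)\leq t_1$ implies $\det A\leq1/\delta_0$. By interpolating second derivatives, we find $H\in C^\infty((0,\infty))$ with
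\[
 H''>0,\qquad H(\delta)=\eta\,\delta^{1-q/2}\ \text{ for }\delta\geq\delta_0,\qquad H''=h''\ \text{ on }(0,\delta_0/2).
\]
This function is positive and decreasing. Near $0$, the difference $H-h$ is affine, so $H(\delta)\to\infty$ as $\delta\to0$.

Next, put $n_1=N_1(\Id)$ and $c_1=(\frac q2-1)(n_1^q+\eta)$. The strictly convex function
\[
 \omega(\delta)=c_1\delta+n_1^q\delta^{1-q/2}+H(\delta)
\]
satisfies $\omega'(1)=0$, so its minimum $c_0$ is attained only at $\delta=1$. Choose $t_0\geq t_1$ so large that
\begin{equation}\label{t0}
 H>c_0\quad\text{on }\big(0,n_1^2/t_0^2\big].
\end{equation}
Let $\Theta:[0,\infty)\to[0,\infty)$ be smooth on $(0,\infty)$ with $\Theta''>0$, with $\Theta'$ bounded, and with $\Theta(t)=t^q$ for $t\leq t_0$. Let $\chi\in C^\infty(\R)$ be convex, with $\chi(t)=0$ for $t\leq4$ and $\chi(t)=t-5$ for $t\geq6$. We define $W(F)=g(F,\det F)$, where
\begin{equation}\label{g}
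 g(F,\delta)=c_1\delta+\delta\,\Theta\Big(\frac{N_1(F)}\delta\Big)+\delta\,\chi\Big(\frac{|F|^2}\delta\Big)+H(\delta)-c_0 .
\end{equation}

\medskip
\textit{Step 2: Verification of {\rm(W1)--(W4)}.}
Smoothness and (W1) follow from the corresponding properties of $N_1$.

We turn to (W2). The function $(t,\delta)\mapsto\delta\chi(t/\delta)$ is convex and nondecreasing in $t$, so the third term in \eqref{g} is convex. The function $\Psi=\Theta\circ N_1$ has a positive definite Hessian away from $0$ by \eqref{composition}. For $F\neq0$ and a direction $(B,t)\neq0$, the second derivative of $g$ at $(F,\delta)$ is thus at least
\[
 \frac1\delta\,D^2\Psi\Big(\frac F\delta\Big)\Big[B-\frac t\delta F,\,B-\frac t\delta F\Big]+H''(\delta)\,t^2>0 .
\]
The function $g$ is of class $C^1$, and $g(0,\cdot)$ is strictly convex. Hence $g$ is strictly convex on its whole domain.

For (W3), let $F\in\GL$ and $\delta=\det F$. The conformal part of $F$ equals $\frac12(F+RFR^T)$, where $R$ is the rotation by $\frac\pi2$. Therefore,
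\[
 N_1(F)\geq n_1|F^+|\geq n_1\sqrt\delta ,
\]
and the second inequality is strict unless $F^-=0$. It follows that
\[
 W(F)\geq c_1\delta+\delta\,\Theta(n_1\delta^{-1/2})+H(\delta)-c_0,
\]
with equality exactly if $F^-=0$. For $\delta\leq n_1^2/t_0^2$, the right-hand side is positive by \eqref{t0}. For all other $\delta$, it equals $\omega(\delta)-c_0$. The latter range contains $\delta=1$ because $H(1)<c_0$. This proves (W3).

For (W4), we note that
\[
 0\leq\delta\,\Theta\Big(\frac{N_1(F)}{\delta}\Big)\leq C|F|\qquad\text{and}\qquad\max\{0,|F|^2-5\delta\}\leq\delta\,\chi\Big(\frac{|F|^2}\delta\Big)\leq|F|^2 .
\]
In particular, $c_1\delta+\delta\chi(|F|^2/\delta)\geq c\,(|F|^2+\delta)$ for some $c>0$. By \eqref{h} and the choice of $H$, we also have $H\leq h+C$ and $h\leq H+C(1+\delta)$. Together with $2\det F\leq|F|^2$, these estimates give (W4).

\medskip
\textit{Step 3: A calibration.}
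Let $f(y)=c_1-(q-1)G(\nabla w(y))$. We claim that
\begin{equation}\label{calibration}
 W(F)\geq\tr\big(\nabla V(y)F\big)+f(y)\det F-c_0\qquad\text{for all }F\in\GL,\ y\in K,
\end{equation}
with equality if and only if $F^{-1}=\nabla w(y)$.

Put $A=F^{-1}$ and $\delta=\det F$, so that $\adj F=\delta A$. Then $N_1(F)/\delta=N_1(A)$ and $|F|^2/\delta=|A|^2/\det A$. Since $\tr\cof B=\tr B$ in two dimensions, we also have
\[
 \tr(\nabla V\,F)=\tr(\cof\nabla V\,\cof F)=\tau:\adj F=\delta\,\tau:A .
\]
After division by $\delta$, inequality \eqref{calibration} thus becomes $\hat G(A)\geq L_y(A)$, where
\begin{align*}
 \hat G(A)&=\Theta(N_1(A))+\chi\Big(\frac{|A|^2}{\det A}\Big)+(\det A)\,H\Big(\frac1{\det A}\Big),\\
 L_y(A)&=\tau(y):A-(q-1)G(\nabla w(y)).
\end{align*}
By Euler's identity, $L_y$ is the tangent plane of $G$ at $\nabla w(y)$.

If $N_1(A)>t_1$, then \eqref{t1} and the convexity of $\Theta$ give
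\[
 \hat G(A)\geq\Theta(N_1(A))\geq t_1^{q-1}N_1(A)>L_y(A).
\]
If $N_1(A)\leq t_1$, then $1/\det A\geq\delta_0$, and \eqref{split} yields
\begin{equation}\label{chain}
 \hat G(A)\geq G_1(A)+\eta(\det A)^{q/2}\geq G(A)\geq L_y(A).
\end{equation}
As $G$ is strictly convex, the last inequality is strict unless $A=\nabla w(y)$. Conversely, $A=\nabla w(y)$ satisfies $N_1(A)\leq t_1$ and $|A|^2\leq4\det A$. For this matrix, equality holds throughout \eqref{chain}. This proves the claim.

\medskip
\textit{Step 4: Minimality and uniqueness.}
Let $v\in\Acal(u)$. We first apply Lemma~\ref{lem:null} to the function $\min\{1,\dist(\cdot,K)\}$, which vanishes on $u(\Omega)$. Since $\det\nabla v>0$ a.e., it follows that $v(x)\in K$ for a.e.\ $x\in\Omega$.

We may therefore use \eqref{calibration} with $F=\nabla v(x)$ and $y=v(x)$. We may also cut off $f$ and $V$ outside a neighbourhood of $K$ and apply Lemma~\ref{lem:null} to them. This gives
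\begin{align*}
 \Ical(v)&\geq\int_\Omega\Big(\tr\big(\nabla V(v)\nabla v\big)+f(v)\det\nabla v-c_0\Big)\dd x\\
 &=\int_\Omega\Big(\tr\big(\nabla V(u)\nabla u\big)+f(u)\det\nabla u-c_0\Big)\dd x=\Ical(u).
\end{align*}
The last equality holds because $\nabla u(x)^{-1}=\nabla w(u(x))$ for $x\neq0$. It also shows that $\Ical(u)<\infty$.

If $\Ical(v)=\Ical(u)$, then the equality case of \eqref{calibration} gives
\[
 \nabla(w\circ v)=\nabla w(v)\nabla v=\Id\quad\text{a.e.\ in }\Omega .
\]
The chain rule applies since $w$ is of class $C^1$ and $v$ is bounded. The trace of $w\circ v$ is that of $w\circ u$, which is the identity. Hence $w(v(x))=x$ a.e., that is, $v=u$.
\end{proof}

\subsection{The equilibrium equations}\label{sec:equilibrium}

\begin{proof}[Proof of Corollary~\ref{cor:equilibrium}]
In $\Omega\setminus\{0\}$, the map $u$ is smooth with positive Jacobian. Small smooth variations with compact support in this set are therefore admissible. Thus, the first equation in \eqref{EL} holds there classically, and the second follows from Lemma~\ref{lem:EM}~a).

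For $x\neq0$ and $y=u(x)$, the difference of the two sides of \eqref{calibration} is minimal at $F=\nabla u(x)$. Differentiating in $F$, we get
\begin{equation}\label{piola}
 DW(\nabla u)=\nabla V(u)^T+f(u)\cof\nabla u .
\end{equation}
Together with the equality in \eqref{calibration}, this shows that both fields in \eqref{EL} are $O(|x|^{2\alpha-2})$. Cutting off a test function on a disc of radius $t$ around the origin thus causes an error of order $t^{2\alpha-1}$. This tends to zero with $t$, since $\alpha>\frac12$. Hence \eqref{EL} holds in the sense of distributions on $\Omega$.

Let $F=\nabla u(x)$ and $A=F^{-1}=\nabla w(y)$. We have $\nabla V^T=\cof(\tau^T)$ and $F^T/\det F=\cof A$. Moreover, $\cof(\tau^TA)=qG(A)\Id-A^T\tau$. By \eqref{piola}, the Cauchy stress is therefore
\[
 \frac{DW(F)F^T}{\det F}=\cof(\tau^TA)+f(y)\Id=c_1\Id+T(\nabla w(y)),
\]
where $T$ is the energy-momentum tensor of $G$. By \eqref{T=S}, the last term is smooth away from the origin and homogeneous of degree $1+\eps$. It is thus of class $C^1$.

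Finally, homogeneity gives $u\in W^{1,p}(\Omega;\R^2)$ for $p<2/(1-\alpha)$ and $u\in W^{2,s}(\Omega;\R^2)$ for $s<2/(2-\alpha)$. It remains to take $\alpha$ close to $1$.
\end{proof}

\end{document}
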